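\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ux}{\underline{x}}
\newcommand{\indic}{\mathbf{1}}
\newcommand{\Te}{\mathrm{Term}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{Mean-field limits of Coulomb-type flows without repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the mean-field limit for first-order particle systems driven by an arbitrary odd kernel whose singularity is at most Coulombic in dimension $d\le 3$, or sub-Coulombic in any dimension. The kernel need not be repulsive or derive from a potential. Convergence holds through collisions, for as long as the limiting density stays H\"older continuous. In particular, the three-dimensional aggregation equation with Newtonian attraction is derived up to its blow-up time from independent point particles without cutoff. For smooth data the rate is $N^{-1/2}$ up to logarithms and the fluctuations are Gaussian. The proof uses no energy and no lower bound on distances. A convex-concave variational problem replaces each linear statistic by a nearby observable on which the forces inside dense clusters do no work. We also show that, in the same generality, the Coulombic statement is false for $d\geq 4$.
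\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main goal and method}
We study the systems
\begin{equation}\label{sys}
\dot x_i=\frac1N\sum_{j\ne i}\K(x_i-x_j),\qquad x_i\in\R^d,\quad i\in\{1,\dots,N\},
\end{equation}
where the odd vector field $\K$ may be as large as $|x|^{-s-1}$. The basic examples are $\K=\mathbb M\nabla\mathsf g$, with $\mathbb M$ a constant matrix and $\mathsf g(x)=|x|^{-s}$, or $\mathsf g(x)=-\log|x|$ if $s=0$. The singularity is \emph{Coulombic} if $s=d-2$ and \emph{sub-Coulombic} if $s<d-2$. The mean-field problem is to show that the empirical measure $\mu_N^t\coloneqq\frac1N\sum_i\delta_{x_i^t}$ follows, as $N\to\infty$, the solution of
\begin{equation}\label{limeq}
\partial_t\mu=-\dv\big((\K*\mu)\mu\big).
\end{equation}

When $\langle\mathbb M\xi,\xi\rangle\le0$, the problem is solved for all $0\le s<d$ and regular $\mu$ by the modulated-energy method of Duerinckx \cite{Due16}, Serfaty \cite{Ser20}, and Nguyen, Rosenzweig and Serfaty \cite{NRS22}; see \cite{Ros26} for a survey. That method needs an energy which does not increase and which penalizes close pairs. There is no such energy for attractive forces or for a general matrix $\mathbb M$. The main example left out is Newtonian attraction in physical space,
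\begin{equation}\label{newton}
d=3,\qquad \K(x)=-\frac{x}{|x|^3}.
\end{equation}
Here \eqref{limeq} is the aggregation equation, or Keller--Segel system without diffusion. Compactly supported H\"older data remain regular until the blow-up time $T_*=(4\pi\|\mu^0\|_{L^\infty})^{-1}$ \cite{BLL12}.

Without an energy, one usually propagates a bound that keeps the particles apart. This works for sub-Coulombic kernels and suitably separated data \cite{Hau09,CCH14,HS25,NS26}. The best result at the Coulomb singularity is due to Nguyen and Serfaty \cite{NS26}. They reach the whole lifespan of the smooth solution when $d\le2$. When $d\ge3$, they obtain convergence for a short time, for initial positions at mutual distance $\gtrsim N^{-1/d}$, and they prove that attractive particles may collide on that time scale. Independent initial positions are much less separated. In $\R^3$ the closest pair is at distance about $N^{-2/3}$, and under \eqref{newton} an isolated pair at that distance collides in a time of order $N^{-1}$.

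Our goal is to prove the mean-field limit \emph{through} collisions. To see the difficulty, fix a length $\ell\ge N^{-1/d}$ at which the empirical measure has bounded density. After the usual symmetrization \cite{Sch96}, the pairs at distance less than $\ell$ contribute
\begin{equation}\label{short}
\frac1{2N^2}\sum_{0<|x_i-x_j|\le\ell}\big(\nabla\phi(x_i)-\nabla\phi(x_j)\big)\cdot\K(x_i-x_j)
\end{equation}
to the time derivative of $\int\phi\,d\mu_N^t$. This is the short-range part of the commutator that \cite{NRS22} controls by the modulated energy. Its terms have size $|x_i-x_j|^{-s}$, so it is unbounded near a collision as soon as $s>0$.

Instead of estimating \eqref{short}, we change the observable. We construct a function of the configuration that differs from $\int\phi\,d\mu_N$ by a small multiple of $\ell^2$ and has the same gradient at all the particles of a dense cluster. Internal forces of such clusters then cancel, however large they are. The key point is quantitative. Let $n=N\ell^d$. Among the particles within distance $r\ell$ of a given one, only $O(nr)$ carry a different gradient. The pairs that still matter are therefore no more crowded than $n$ equally spaced points on a segment, and \eqref{short} is replaced by a quantity of size
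\[
\ell^{d-s}\,\frac1n\sum_{1\le q\le n}\Big(\frac nq\Big)^{s}.
\]
For $d=3$ and $s=1$ this is $\ell^2\log n$. It follows that the length above which $\mu_N^t$ resembles $\mu^t$ needs a time $c/\log n$ to double. Since $n'=Cn\log n$ has global solutions, this length stays microscopic on bounded time intervals.

\subsection{Assumptions and statement of main results}
Let $d\ge2$ and $0\le s\le d-2$. We assume that $\K\in C^\infty(\R^d\setminus\{0\};\R^d)$ satisfies
\begin{equation}\label{assK}
\K(-x)=-\K(x),\qquad |\nabla^{\otimes k}\K(x)|\le A_k|x|^{-s-1-k}\quad\forall k\ge0 .
\end{equation}

We do not single out a collision rule. Fix $A>0$. An absolutely continuous curve $\ux_N:[0,T]\to(\R^d)^N$ is an \emph{admissible trajectory} if, for almost every $t$, there are vectors $F_{ij}$ such that
\begin{equation}\label{adm1}
\dot x_i=\frac1N\sum_{j=1}^NF_{ij},\qquad F_{ij}=-F_{ji},
\end{equation}
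and
\begin{equation}\label{adm2}
|F_{ij}-\K(x_i-x_j)|\le \frac{A}{|x_i-x_j|^{s+1}}\,\indic_{|x_i-x_j|\le N^{-1/d}}\qquad\text{whenever }x_i\ne x_j .
\end{equation}
This class contains the classical solutions of \eqref{sys}, the solutions with an arbitrarily small cutoff, and the solutions for \eqref{newton} in which colliding particles stick together; see Section \ref{ssec:dyn}.

We assume that $(\mu^t)_{t\in[0,T]}$ is a weakly continuous curve of probability densities, solving \eqref{limeq} in the sense of distributions, such that for some $0<\theta<1$ and $L\ge1$,
\begin{equation}\label{assmu}
\supp\mu^t\subset B(0,L),\qquad\|\mu^t\|_{C^{0,\theta}}\le L\qquad\forall t\in[0,T].
\end{equation}

Fix an exponent $\gamma\in(1,1+\theta)$. Let $\B(a,R)$ be the set of $C^3$ functions $\phi$ supported in $B(a,R)$ with $\|\nabla^{\otimes k}\phi\|_{L^\infty}\le R^{-k}$ for $0\le k\le3$. The \emph{discrepancy} of a signed measure $f$ above the scale $\ell\in(0,1]$ is
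\begin{equation}\label{defD}
D_\ell(f)\coloneqq\sup_{\ell\le R\le1}\ \sup_{a\in\R^d}\ \sup_{\phi\in\B(a,R)}\ \frac{1}{\ell^\gamma R^{d-\gamma}}\Big|\int\phi\,df\Big| .
\end{equation}
Thus $D_\ell(\mu_N-\mu)\le1$ says that averages of $\mu_N$ and $\mu$ at scale $R\ge\ell$ differ by $O((\ell/R)^\gamma)$. Finally, we set
\begin{equation}\label{defom}
\omega(\ell)\coloneqq\ell^{d-2-s}\,\Gamma(N\ell^d),\qquad
\Gamma(n)\coloneqq\begin{cases}1,&s<1,\\ \log(2n),&s=1,\\ n^{s-1},&s>1.\end{cases}
\end{equation}

Our main result is deterministic.

\begin{theorem}\label{thm:main}
Suppose that $d\le3$ or $s<d-2$, and that \eqref{assK} and \eqref{assmu} hold. There is a constant $C$, depending only on $d,s,\theta,\gamma,T,L,A$ and the $A_k$, with the following property. Let $\ux_N$ be an admissible trajectory, and let $\ell_0\in[N^{-1/d},1]$ be such that $D_{\ell_0}(\mu_N^0-\mu^0)\le1$. If $1\le s<d-2$, assume also that $\omega(\ell_0)\le1/C$. Put
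\begin{equation}\label{ellT}
\ell\coloneqq\begin{cases}\ell_0\,(2N\ell_0^3)^{C}&\text{if }d=3,\ s=1,\\ C\ell_0&\text{otherwise.}\end{cases}
\end{equation}
If $\ell\le1$, then for all $t\in[0,T]$ and $\varphi\in C^{1,\theta}(\R^d)$,
\begin{equation}\label{concl}
D_\ell(\mu_N^t-\mu^t)\le1,\qquad\Big|\int\varphi\,d(\mu_N^t-\mu^t)\Big|\le C\ell^\gamma\|\varphi\|_{C^{1,\theta}} .
\end{equation}
\end{theorem}

Independent initial positions satisfy these hypotheses.

\begin{theorem}\label{thm:iid}
Suppose that $d\le3$ or $s<d-2$, and that \eqref{assK} and \eqref{assmu} hold. Let $x_1^0,\dots,x_N^0$ be independent with law $\mu^0$. For large $N$, with probability at least $1-N^{-2}$, every admissible trajectory issued from $\ux_N^0$ satisfies
\begin{equation}\label{rate}
\sup_{t\in[0,T]}\ \sup_{\|\varphi\|_{C^{1,\theta}}\le1}\Big|\int\varphi\,d(\mu_N^t-\mu^t)\Big|\le(\log N)^C\,N^{-\min\{\frac\gamma d,\frac12\}} .
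\end{equation}
\end{theorem}

If $d=3$ and $\theta>\frac12$, we may take $\gamma=\frac32$, and the exponent in \eqref{rate} is $\frac12$. This is optimal, and we can identify the fluctuations. Write $v^t\coloneqq\K*\mu^t$, and let
\[
\mathcal L^t\phi(x)\coloneqq v^t(x)\cdot\nabla\phi(x)-\int\K(x-y)\cdot\nabla\phi(y)\,d\mu^t(y)
\]
be the adjoint of the linearization of \eqref{limeq}.

\begin{theorem}\label{thm:clt}
In the setting of Theorem \ref{thm:iid}, let $d=3$ and $\mu\in C^\infty([0,T]\times\R^3)$. Given $t\in[0,T]$ and $\varphi\in C_c^\infty(\R^3)$, let $\phi^\tau$ solve $\partial_\tau\phi^\tau+\mathcal L^\tau\phi^\tau=0$ on $[0,t]$ with $\phi^t=\varphi$. For large $N$, with probability at least $1-N^{-2}$, every admissible trajectory issued from $\ux_N^0$ satisfies
\begin{equation}\label{clt}
\Big|\int\varphi\,d(\mu_N^t-\mu^t)-\int\phi^0\,d(\mu_N^0-\mu^0)\Big|\le(\log N)^C\,N^{-2/3}.
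\end{equation}
Consequently, for any measurable choice of trajectories, $\sqrt N\int\varphi\,d(\mu_N^t-\mu^t)$ converges in law to a centered Gaussian variable with variance $\mathrm{Var}_{\mu^0}(\phi^0)$.
\end{theorem}

The restriction on the dimension cannot be removed from these statements.

\begin{proposition}\label{prop:fail}
Let $d\ge4$, $s=d-2$, $\K=0$ and $A>0$. Let $\mu^0$ be a smooth, compactly supported probability density with $\mu^0(0)>0$, so that $\mu^t=\mu^0$ solves \eqref{limeq}. There are constants $c,C>0$, times $t_N\to0$, and admissible trajectories with
\[
D_{\ell_0}(\mu_N^0-\mu^0)\le1,\qquad\ell_0=C(N^{-1}\log N)^{1/d},
\]
such that $\mu_N^t$ has an atom of mass at least $c$ for all $t\ge t_N$.
\end{proposition}

\begin{remark}
For the kernel \eqref{newton}, the three theorems apply for every $T<T_*$. For independent data, the proof gives \eqref{concl} with $N\ell^3\le(\log N)^C$. By \eqref{mass} below, no aggregate formed before time $T$ then contains more than $(\log N)^C$ particles.
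\end{remark}

\begin{remark}
If the trajectories are selected symmetrically in the labels, Theorem \ref{thm:iid} yields propagation of chaos in the usual way. If $s<1$, Theorem \ref{thm:main} gives convergence from \emph{any} initial configurations with $\mu_N^0\rightharpoonup\mu^0$, because $D_{\ell_0}(\mu_N^0-\mu^0)\to0$ for each fixed $\ell_0$.
\end{remark}

\subsection{Allowable dynamics and related work}\label{ssec:dyn}
We describe two ways of continuing \eqref{sys} past collisions.

\emph{Sticky particles.} Let $\K(x)=-x/|x|^{s+2}$ and $\K(0)=0$, and let particles that meet stay together. Write $e_{ij}$ for the unit vector along $x_i-x_j$, with $e_{ij}=0$ if $x_i=x_j$. Between mergers, a Morawetz-type computation gives
\[
\frac d{dt}\sum_{i,k}|x_i-x_k|=\frac1N\sum_{i,j,k}(e_{ik}-e_{jk})\cdot\K(x_i-x_j)\le-\frac2N\sum_{i,j:\,x_i\ne x_j}\frac1{|x_i-x_j|^{s+1}} .
\]
Indeed, every term of the middle sum is nonpositive by convexity of the norm, and we kept those with $k\in\{i,j\}$. So the velocities are integrable up to the next collision, and the positions converge. Restarting at most $N-1$ times gives a global admissible trajectory, in which distinct points interact through exactly $\K$.

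\emph{Vanishing regularization.} For any $\K$ as in \eqref{assK}, remove the singularity with a smooth radial cutoff at a scale $\eta\ll N^{-1/d}$. The resulting trajectories are global, and admissible with $A=A_0$. For fixed $N$, Proposition \ref{prop:ren}(ii) with $\ell=1$ shows that their empirical measures have bounded first moment and are weakly equicontinuous in time, uniformly in $\eta$. They therefore converge along subsequences as $\eta\to0$. Each limit agrees with the classical solution up to its first collision, and inherits \eqref{concl}, \eqref{rate} and \eqref{clt}. This is the kind of continuation used for $d\le2$ in \cite{NS26}.

Besides the works already cited, Bresch, Jabin and Wang \cite{BJW23} treat logarithmic attraction in the presence of noise. Bresch, Duerinckx and Jabin \cite{BDJ24} prove propagation of chaos, at the level of the Liouville equation, for odd kernels with $|x|\K$ locally square integrable. They require an integrability condition on $\dv\K$, whereas the divergence of \eqref{newton} is a Dirac mass.

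Our proof borrows three ideas. From \cite{NS26} we take the use of a multiscale $L^\infty$ distance whose smallest scale is given up after each time step. The observation that internal forces do not move the center of mass of a cluster is classical for a fixed number of point vortices \cite{MP94,DGC21}. The fact that a penalty $\sum|y_i-y_j|$ fuses nearby points is the basis of sum-of-norms clustering \cite{HJBV11,LOL11}, of which Dunlap and Mourrat \cite{DM21} studied a localized version. The saddle-point construction of Section \ref{sec:rigid}, the counting estimate \eqref{Wd}, and their use for singular dynamics appear to be new.

Some questions remain open. Proposition \ref{prop:fail} exploits the freedom in \eqref{adm2}, so it does not decide whether the \emph{exact} attractive Coulomb flow has a mean-field limit when $d\ge4$. We also do not treat super-Coulombic kernels, noise, or second-order dynamics.

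\subsection{Organization of article}
Section \ref{sec:disc} collects the consequences of a bound on the discrepancy. Section \ref{sec:rigid}, the core of the paper, constructs the modified observables. In Section \ref{sec:ren} we use them to remove the short-range forces from the dynamics, and in Section \ref{sec:Gron} we prove Theorem \ref{thm:main}. Theorems \ref{thm:iid} and \ref{thm:clt} are proved in Section \ref{sec:iid}, and Proposition \ref{prop:fail} in Section \ref{sec:fail}.

\subsection{Notation}
All balls are closed. We write $a\lesssim b$ or $a=O(b)$ when $|a|\le Cb$. Unless stated otherwise, $C$ depends only on the parameters listed in Theorem \ref{thm:main}. We abbreviate $x_{ij}=x_i-x_j$, and likewise $y_{ij}$ and $z_{ij}$. A \emph{dyadic} number is one of $1,\frac12,\frac14,\dots$, and sums over $r$ run over dyadic numbers. With $[\,\cdot\,]_\theta$ the H\"older seminorm, we set
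\[
\|g\|_{(r)}\coloneqq\|g\|_{L^\infty}+r\|\nabla g\|_{L^\infty}+r^{1+\theta}[\nabla g]_\theta ,
\qquad\text{so that}\quad\|g\|_{(r)}\lesssim\sum_{k=0}^2r^k\|\nabla^{\otimes k}g\|_{L^\infty}.
\]
We fix a smooth radial function $0\le\chi\le1$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. The convolution of two vector fields includes their scalar product.

\section{The discrepancy}\label{sec:disc}
It is immediate from \eqref{defD} that
\begin{equation}\label{mono}
D_{\ell'}(f)\le(\ell/\ell')^\gamma D_\ell(f)\qquad\text{for }\ell\le\ell'\le1 .
\end{equation}
In the rest of this section, $\mu$ is a probability density obeying the bounds \eqref{assmu}, $\mu_N$ is a probability measure, and $f\coloneqq\mu_N-\mu$ satisfies $D_\ell(f)\le1$.

\subsection{Less regular test functions}

\begin{lemma}\label{lem:test}
We have
\begin{equation}\label{mass}
\mu_N(B(a,r))+|f|(B(a,r))\lesssim r^d\qquad\forall a\in\R^d,\ r\ge\ell .
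\end{equation}
If $\ell\le r\le1$ and $g\in C^{1,\theta}$ is supported in a ball of radius $R\ge r$, then
\begin{equation}\label{testloc}
\Big|\int g\,df\Big|\lesssim R^d\,(\ell/r)^\gamma\,\|g\|_{(r)} .
\end{equation}
With no condition on the support of $g$,
\begin{equation}\label{testglob}
\Big|\int g\,df\Big|\lesssim(\ell/r)^\gamma\,\|g\|_{(r)} .
\end{equation}
\end{lemma}

\begin{proof}
Testing $f$ against a nonnegative bump function in $\B(a,\ell)$ gives $\mu_N(B(a,\ell/2))\lesssim\ell^d$. A covering argument yields \eqref{mass}.

For \eqref{testloc}, normalize $\|g\|_{(r)}=1$. Let $r_j=2^{-j}r$ for $0\le j\le J$, where $\ell\le r_J<2\ell$. Let $g_j$ be the convolution of $g$ with a fixed even mollifier rescaled to $B(0,r_j)$, and let $g_{-1}=0$. Such convolutions preserve affine functions, so Taylor's formula gives
\[
\|\nabla^{\otimes k}(g_j-g_{j-1})\|_{L^\infty}\lesssim2^{-j(1+\theta)}r_j^{-k}\quad(0\le k\le3),\qquad\|g-g_J\|_{L^\infty}\lesssim(\ell/r)^{1+\theta}.
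\]
A partition of unity at scale $r_j$ writes $g_j-g_{j-1}$ as a combination of $O((R/r_j)^d)$ functions from the classes $\B(a,r_j)$, with coefficients $O(2^{-j(1+\theta)})$. Using \eqref{mass} for $g-g_J$, we obtain
\[
\Big|\int g\,df\Big|\lesssim R^d\sum_{j=0}^J2^{-j(1+\theta)}(\ell/r_j)^\gamma+R^d(\ell/r)^{1+\theta}\lesssim R^d(\ell/r)^\gamma,
\]
because $\gamma<1+\theta$.

For \eqref{testglob}, let $\chi_L=\chi(\cdot/L)$ and apply \eqref{testloc} to $\chi_Lg$. Since $\chi_L=1$ on $\supp\mu$ and $f$ has total mass zero, the rest is bounded by
\[
\|g\|_{L^\infty}\int(1-\chi_L)\,d\mu_N=-\|g\|_{L^\infty}\int\chi_L\,df\lesssim\ell^\gamma\|g\|_{L^\infty}.\qedhere
\]
\end{proof}

\subsection{Velocity fields}
We decompose the kernel by setting
\[
\K_{\le r}\coloneqq\chi(\cdot/r)\K,\qquad\K_{>r}\coloneqq\K-\K_{\le r},\qquad\K_r\coloneqq\K_{\le r}-\K_{\le r/2}.
\]
All these kernels are odd. The kernel $\K_{>1}$ is bounded together with its derivatives. For $r\le1$, the kernel $\K_r$ is supported in $B(0,2r)$, and $|\nabla^{\otimes k}\K_r|\lesssim_kr^{1-d-k}$ because $s\le d-2$. Since $\K_r$ and its derivatives have integral zero,
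\begin{equation}\label{Krh}
\|\nabla^{\otimes k}\K_r*g\|_{L^\infty}\lesssim_kr^{1+\alpha-k}[g]_\alpha,\qquad0<\alpha\le1 .
\end{equation}

\begin{lemma}\label{lem:vel}
Suppose that $\ell$ is dyadic, and let $v=\K*\mu$ and $V=\K_{>\ell}*\mu_N$. For $\ell<r\le1$ and $k\le2$,
\begin{gather}
\|v\|_{C^{1,\theta}}\lesssim1,\qquad\|\K_{\le\ell}*\mu\|_{L^\infty}\lesssim\ell^{1+\theta},\label{vel1}\\
\|\nabla^{\otimes k}\K_r*f\|_{L^\infty}\lesssim r^{1-k}(\ell/r)^\gamma,\qquad\|\nabla^{\otimes k}\K_{>1}*f\|_{L^\infty}\lesssim\ell^\gamma,\label{vel2}\\
\|V-v\|_{L^\infty}\lesssim\ell,\qquad\|\nabla V\|_{L^\infty}\lesssim1 .\label{vel3}
\end{gather}
\end{lemma}

\begin{proof}
Summing \eqref{Krh} over $r$, with $g=\mu$ and $\alpha=\theta$, gives \eqref{vel1}. For the H\"older seminorm we use $\sum_r\min\{r^\theta,r^{\theta-1}|x-y|\}\lesssim|x-y|^\theta$. The same summation gives $\|\nabla(\K_{\le\ell}*\mu)\|_{L^\infty}\lesssim1$. The bounds \eqref{vel2} are instances of \eqref{testloc} and \eqref{testglob}. Finally,
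\begin{equation}\label{Vv}
V-v=-\K_{\le\ell}*\mu+\K_{>1}*f+\sum_{\ell<r\le1}\K_r*f,
\end{equation}
and \eqref{vel3} follows because $\gamma>1$.
\end{proof}

\section{Modified linear statistics}\label{sec:rigid}
This section involves no dynamics. Lengths are measured in units of $\ell$, so that $n$ stands for $N\ell^d$. The weight $w$ localizes the estimates, and $1/\kappa$ is the scale on which the test function varies.

\begin{proposition}\label{prop:W}
For each $\Lambda\ge1$ there are $\ep_0,C>0$, depending only on $d,s,\Lambda$, such that the following holds. Let $n\ge1$, $0<\kappa\le1$ and $0<\ep\le\ep_0$. Let $\phi\in C^3(\R^d)$ and $w\in C^2(\R^d)$ satisfy $w>0$ and
\begin{equation}\label{assw}
|\nabla w|+|\nabla^{\otimes2}w|\le\Lambda\kappa w,\qquad|\nabla^{\otimes2}\phi|\le w,\qquad|\nabla^{\otimes3}\phi|\le\kappa w .
\end{equation}
Let $\Omega$ be the open set of configurations $X=(x_1,\dots,x_N)$ such that each closed unit ball contains $x_i$ for at most $\Lambda n$ indices $i$. Then there is a function $W\in C^1(\Omega)$ which, with $u_i\coloneqq\nabla_{x_i}W$, has the following properties at every $X\in\Omega$. First,
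\begin{equation}\label{Wa}
\Big|W-\sum_i\phi(x_i)\Big|\le C\ep\sum_iw(x_i),
\end{equation}
and for every Lipschitz vector field $b$,
\begin{equation}\label{Wb}
\Big|\sum_i\big(u_i-\nabla\phi(x_i)\big)\cdot b(x_i)\Big|\le C\sum_iw(x_i)\big(\kappa|b(x_i)|+\|\nabla b\|_{L^\infty}\big).
\end{equation}
Second, for every $i$,
\begin{gather}
|u_i-u_j|\le Cw(x_i)|x_{ij}|\qquad\text{if }|x_{ij}|\le2,\label{Wc}\\
\#\{j:|x_{ij}|\le r,\ u_j\ne u_i\}\le C\ep^{-1}nr\qquad\text{if }0\le r\le2,\label{Wd}\\
\frac1n\sum_{j:\,0<|x_{ij}|\le2}\frac{|u_i-u_j|}{|x_{ij}|^{s+1}}\le C\ep^{-s}\,\Gamma(n)\,w(x_i).\label{We}
\end{gather}
\end{proposition}

\begin{proof}
Let $\delta\in(0,\frac12)$ be a small constant, to be chosen in terms of $d$ and $\Lambda$, and let $\ep_0=\delta^2$. Replacing $w$ by $w/\delta$ only changes the final value of $C$. We may therefore assume that
\begin{equation}\label{assw2}
|\nabla^{\otimes2}\phi|\le\delta w,\qquad|\nabla^{\otimes3}\phi|\le\delta\kappa w .
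\end{equation}
In this proof, constants depend on $d,s,\Lambda$ and not on $\delta$ or $\ep$. We use two facts repeatedly: $w(x)\lesssim w(y)$ when $|x-y|\le30$, and a ball of radius $30$ contains $O(n)$ of the points $x_i$.

Let $P(x)\coloneqq|x|\chi(x/8)$. This function is even, Lipschitz, and supported in $B(0,16)$. It equals $|x|$ on $B(0,8)$, and $P-|\cdot|$ is smooth with bounded Hessian. We write $\partial P(x)=\{\nabla P(x)\}$ for $x\ne0$, and $\partial P(0)=B(0,1)$. For configurations $X,Y,Z$, define
\begin{align}
J(X,Y,Z)&\coloneqq\sum_i\Big(\phi(y_i)+\nabla\phi(y_i)\cdot(x_i-y_i)+w(y_i)H_i\Big),\label{defJ}\\
H_i&\coloneqq\frac12|x_i-y_i|^2-\frac12|x_i-z_i|^2+\frac\ep n\sum_j\big(P(y_{ij})-P(z_{ij})\big).\notag
\end{align}
With $Q(X)\coloneqq\prod_iB(x_i,\delta)$, we set
\begin{equation}\label{defW}
W(X)\coloneqq\min_{Y\in Q(X)}\ \max_{Z\in Q(X)}J(X,Y,Z).
\end{equation}
The corner of $P$ will collapse dense clusters, both in $Y$ and in $Z$. We use two auxiliary configurations with a common weight so that the terms $|x_i|^2$ cancel. Thus $J$ is \emph{affine} in $X$, with
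\begin{equation}\label{slope}
\nabla_{x_i}J=\nabla\phi(y_i)+w(y_i)(z_i-y_i).
\end{equation}

\medskip\noindent{\bf The saddle point.}
Fix $X\in\Omega$ and $Z\in Q(X)$. Consider the second distributional derivative of $J$ along a segment $y_i+\tau\xi_i$ in $Q(X)$. By \eqref{assw2}, the terms containing $\phi$ contribute at least $-C\delta\sum_iw(y_i)|\xi_i|^2$. The two squares in $H_i$, multiplied by $w(y_i)$, contribute at least $(1-C\delta)w(y_i)|\xi_i|^2$. Since the norm is convex, the second derivative of $w(y_i)(P(y_{ij})-P(z_{ij}))$ is at least $-Cw(y_i)(|\xi_i|^2+|\xi_j|^2)$, and it vanishes if $|x_{ij}|>17$. The total is therefore at least
\[
(1-C\delta-C\ep)\sum_iw(y_i)|\xi_i|^2 .
\]
For small $\delta$, the function $J$ is thus strictly convex in $Y$. The same computation, now with fixed weights, shows that it is strictly concave in $Z$. By the minimax theorem, $J(X,\cdot,\cdot)$ has a saddle point in $Q(X)\times Q(X)$, and it is unique. From now on $(Y,Z)$ denotes this point, and $w_i\coloneqq w(y_i)$.

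As a function of $Y'$, the difference $J(X,Y',Z)-\frac\ep n\sum_{i,j}w_i|y'_{ij}|$ is differentiable at $Y'=Y$. Indeed, its only nonsmooth terms are $(w(y_i')-w_i)|y'_{ij}|$, whose first factor vanishes at $Y$. The first-order condition for a minimum and the sum rule for convex subdifferentials then give vectors $p_{ij}=-p_{ji}\in\partial P(y_{ij})$ and multipliers $\lambda_i\ge0$ such that
\[
(w_i+\lambda_i)(x_i-y_i)=\nabla^{\otimes2}\phi(y_i)(x_i-y_i)+H_i\nabla w(y_i)+\frac\ep n\sum_k(w_i+w_k)p_{ik}.
\]
Here $\lambda_i=0$ unless $|x_i-y_i|=\delta$. Since $H_i=O(\delta^2)$, the right-hand side is $O(\delta^2w_i)$. So $|x_i-y_i|\le\delta/2$ for small $\delta$, and $\lambda_i=0$. The same argument applies to $Z$. It gives $|x_i-z_i|\le\delta/2$ and vectors $q_{ij}=-q_{ji}\in\partial P(z_{ij})$. We arrive at
\begin{align}
x_i&=y_i+G_i+\frac\ep n\sum_k\Big(1+\frac{w_k}{w_i}\Big)p_{ik},\label{ELy}\\
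x_i&=z_i+\frac\ep n\sum_k\Big(1+\frac{w_k}{w_i}\Big)q_{ik},\label{ELz}
\end{align}
where $G_i\coloneqq w_i^{-1}\big(\nabla^{\otimes2}\phi(y_i)(x_i-y_i)+H_i\nabla w(y_i)\big)$.

\medskip\noindent{\bf The gradient.}
By compactness and uniqueness, the saddle point depends continuously on $X$. Let $X'$ be close to $X$, with saddle point $(Y',Z')$. Then $Y,Z,Y',Z'$ all lie in $Q(X)\cap Q(X')$, and the saddle inequalities give
\[
J(X',Y',Z)-J(X,Y',Z)\le W(X')-W(X)\le J(X',Y,Z')-J(X,Y,Z').
\]
In view of \eqref{slope}, $W$ is of class $C^1$ and
\begin{equation}\label{ui}
u_i=\nabla\phi(y_i)+w(y_i)(z_i-y_i).
\end{equation}
In particular, $u_i=u_j$ whenever $y_i=y_j$ and $z_i=z_j$.

\medskip\noindent{\bf Proof of \eqref{Wa} and \eqref{Wb}.}
We have $W(X)\le J(X,X,Z)\le\sum_i\phi(x_i)+C\ep\sum_iw(x_i)$. In the other direction, Taylor's formula and \eqref{assw2} give
\[
W(X)\ge J(X,Y,X)\ge\sum_i\Big(\phi(x_i)+\big(\tfrac12-C\delta\big)w_i|x_i-y_i|^2-C\ep w_i\Big).
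\]
This proves \eqref{Wa}. Next, we compute $z_i-y_i$ from \eqref{ELy} and \eqref{ELz} and insert it into \eqref{ui}:
\[
u_i=\nabla\phi(y_i)+\nabla^{\otimes2}\phi(y_i)(x_i-y_i)+H_i\nabla w(y_i)+\frac\ep n\sum_k(w_i+w_k)(p_{ik}-q_{ik}).
\]
The first three terms add up to $\nabla\phi(x_i)+O(\kappa w_i)$. The last summand is antisymmetric in $(i,k)$, is $O(w_i)$, and vanishes if $|x_{ik}|>17$. When it is multiplied by $b(x_i)$ and summed, we may replace $b(x_i)$ by $\frac12(b(x_i)-b(x_k))$. This proves \eqref{Wb}.

\medskip\noindent{\bf Comparison of two particles.}
Let $|x_{ij}|\le2$, so that $|y_{ij}|,|z_{ij}|\le3$, and put $m\coloneqq|x_{ij}|+|y_{ij}|+|z_{ij}|$. We subtract the equations \eqref{ELy} for $i$ and $j$, and make three observations.
\begin{itemize}
\item We have $H_i-H_j=O(\delta m)$. The function $\nabla^{\otimes2}\phi/w$ and its gradient are $O(\delta)$, while $\nabla w/w$ and its gradient are $O(1)$. Hence $G_i-G_j=O(\delta m)$.
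\item Replacing $w_k/w_j$ by $w_k/w_i$ in the equation for $j$ costs $O(\ep|y_{ij}|)$.
\item If $|y_{ik}|>4$, the segment from $y_{ik}$ to $y_{jk}$ stays at distance at least $1$ from the origin, so $p_{ik}-p_{jk}=O(|y_{ij}|)$. Only $O(n)$ of these differences are nonzero, and together they contribute $O(\ep|y_{ij}|)$.
\end{itemize}
Consequently,
\begin{equation}\label{diff}
x_{ij}=y_{ij}+\frac\ep n\sum_{k:\,|y_{ik}|\le4}\Big(1+\frac{w_k}{w_i}\Big)(p_{ik}-p_{jk})+O(\delta m).
\end{equation}
In this sum $|y_{jk}|\le7$. Thus $p_{ik}$ and $p_{jk}$ are subgradients of the norm at two points whose difference is $y_{ij}$, and
\begin{equation}\label{pos}
(p_{ik}-p_{jk})\cdot y_{ij}\ge0 .
\end{equation}
Define $\sigma_{ij}\coloneqq0$ if $y_i=y_j$, and otherwise
\[
\sigma_{ij}\coloneqq\sum_{k:\,|y_{ik}|\le4}(p_{ik}-p_{jk})\cdot\frac{y_{ij}}{|y_{ij}|}\ge0 .
\]
Taking the scalar product of \eqref{diff} with $y_{ij}/|y_{ij}|$ gives $|y_{ij}|+\frac\ep n\sigma_{ij}\le|x_{ij}|+C\delta m$. This inequality is trivial when $y_i=y_j$. Equation \eqref{ELz} gives the same inequality for $z_{ij}$ and the analogous quantity $\sigma_{ij}'$. Adding the two and taking $\delta$ small, we find
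\begin{equation}\label{key}
|y_{ij}|+|z_{ij}|+\frac\ep n(\sigma_{ij}+\sigma'_{ij})\le C|x_{ij}| .
\end{equation}
Together with \eqref{ui}, this proves \eqref{Wc}.

\medskip\noindent{\bf The counting estimate.}
Fix $i$ and $r\le2$. Cover the unit sphere by $O(1)$ caps, in each of which any two vectors have scalar product at least $\frac12$. For one such cap, let $E$ be the set of indices $k$ such that $|x_{ik}|\le r$, $y_k\ne y_i$, and $y_{ik}/|y_{ik}|$ lies in the cap. Suppose that $E$ is not empty. Among the points $y_k$ with $k\in E$, choose a point $y^*$ farthest from $y_i$, and set
\[
e\coloneqq\frac{y_i-y^*}{|y_i-y^*|},\qquad E^*\coloneqq\{k\in E:y_k=y^*\}.
\]
By antisymmetry $\sum_{j,k\in E^*}p_{jk}=0$, so there is $j\in E^*$ with $\sum_{k\in E^*}p_{jk}\cdot e\le0$. For $k\in E\setminus E^*$, the vector $p_{jk}$ is a positive multiple of $y^*-y_k$, and
\[
(y^*-y_k)\cdot e\le-|y_i-y^*|+|y_{ik}|\le0 .
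\]
Hence $\sum_{k\in E}p_{jk}\cdot e\le0$. On the other hand, $p_{ik}\cdot e\ge\frac12$ for every $k\in E$. By \eqref{pos}, the indices outside $E$ contribute a nonnegative amount to $\sigma_{ij}$. Therefore \eqref{key} gives
\[
\tfrac12\#E\le\sigma_{ij}\le C\ep^{-1}nr .
\]
Summing over the caps bounds the number of $k$ with $|x_{ik}|\le r$ and $y_k\ne y_i$. The same argument applies to $Z$, and \eqref{Wd} follows from \eqref{ui}.

Finally, order the $O(n)$ indices $j$ with $|x_{ij}|\le2$ and $u_j\ne u_i$ by increasing $|x_{ij}|$. By \eqref{Wd}, the $q$-th one satisfies $|x_{ij}|\ge\ep q/(Cn)$. By \eqref{Wc}, the left-hand side of \eqref{We} is then at most
\[
\frac{Cw(x_i)}n\sum_{1\le q\le Cn}\Big(\frac n{\ep q}\Big)^s\lesssim\ep^{-s}\,\Gamma(n)\,w(x_i).\qedhere
\]
\end{proof}

\section{Renormalization of the short-range interaction}\label{sec:ren}
We now show that the forces of range $\ell$ have a small effect after integration in time. Nothing is assumed about the configuration below the scale $\ell$.

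\begin{proposition}\label{prop:ren}
Let $\ux_N$ be an admissible trajectory, let $N^{-1/d}\le\ell\le R\le1$, and set $V^t\coloneqq\K_{>\ell}*\mu_N^t$. Suppose that for $t\in[t_0,t_1]$,
\[
\sup_a\mu_N^t(B(a,\ell))\le\Lambda\ell^d,\qquad\|\nabla V^t\|_{L^\infty}\le\Lambda .
\]
Let $\zeta\in C^1([t_0,t_1];\R^d)$ and $\phi\in C^3(\R^d)$, and assume one of the following:
\begin{enumerate}
\item[(i)] $\phi\in\B(0,R)$ and $|V^t(\zeta^t)-\dot\zeta^t|\le\Lambda R$ for all $t$;
\item[(ii)] $R=1$, $\zeta=0$, $\|V^t\|_{L^\infty}\le\Lambda$ for all $t$, and $|\nabla^{\otimes2}\phi|,|\nabla^{\otimes3}\phi|\le1$.
\end{enumerate}
Then, for $0<\ep\le\ep_0$,
\begin{multline}\label{ren}
\bigg|\Big[\int\phi(x-\zeta^t)\,d\mu_N^t\Big]_{t_0}^{t_1}-\int_{t_0}^{t_1}\!\!\int\nabla\phi(x-\zeta^t)\cdot(V^t-\dot\zeta^t)\,d\mu_N^t\,dt\bigg|\\
\le C\ell^2R^{d-2}\Big(\ep+(t_1-t_0)\big(1+\ep^{-s}\omega(\ell)\big)\Big).
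\end{multline}
The constants $\ep_0$ and $C$ depend only on $d,s,\Lambda,A,A_0$.
\end{proposition}

\begin{proof}
Let $n=N\ell^d$ and $\kappa=\ell/R$. We rescale by setting
\[
\tilde x_i\coloneqq\frac{x_i-\zeta}\ell,\qquad\tilde\phi(y)\coloneqq\kappa^{-2}\phi(\ell y),\qquad b^t(y)\coloneqq\frac{V^t(\zeta^t+\ell y)-\dot\zeta^t}\ell .
\]
Take $w(y)=2^{d+1}(1+\kappa^2|y|^2)^{-d-1}$ in case (i), and $w=1$ in case (ii). After increasing $\Lambda$, the pair $(\tilde\phi,w)$ satisfies \eqref{assw}, and the configuration $\tilde X^t=(\tilde x_i^t)_i$ stays in $\Omega$. Moreover,
\begin{equation}\label{wsum}
\frac1N\sum_iw(\tilde x_i)\big(1+\kappa|b(\tilde x_i)|+\|\nabla b\|_{L^\infty}\big)\lesssim R^d .
\end{equation}
This is clear in case (ii). In case (i) it holds because $\kappa|b(y)|\le\Lambda(1+\kappa|y|)$ and every ball of radius $R$ has $\mu_N$-measure $O(R^d)$.

By \eqref{adm1},
\[
\frac{d\tilde x_i}{dt}=b(\tilde x_i)+\frac{\ell^{d-2-s}}n\sum_jS_{ij},\qquad S_{ij}\coloneqq\ell^{s+1}\big(F_{ij}-\K_{>\ell}(x_{ij})\big)=-S_{ji}.
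\]
Since $\ell\ge N^{-1/d}$, assumption \eqref{adm2} gives $|S_{ij}|\lesssim|\tilde x_{ij}|^{-s-1}\indic_{|\tilde x_{ij}|\le2}$ whenever $x_i\ne x_j$.

Let $W$ be given by Proposition \ref{prop:W}. The function $\mathcal W(t)\coloneqq\kappa^2N^{-1}W(\tilde X^t)$ is absolutely continuous. By \eqref{Wa} and \eqref{wsum}, it differs from $\int\phi(x-\zeta^t)\,d\mu_N^t$ by $O(\ep\kappa^2R^d)$. For almost every $t$,
\[
\frac{d\mathcal W}{dt}=\frac{\kappa^2}N\sum_iu_i\cdot b(\tilde x_i)+\frac{\kappa^2\ell^{d-2-s}}{2Nn}\sum_{i,j}(u_i-u_j)\cdot S_{ij}.
\]
By \eqref{Wb} and \eqref{wsum}, the first term equals $\int\nabla\phi(x-\zeta)\cdot(V-\dot\zeta)\,d\mu_N+O(\kappa^2R^d)$. In the second term, the pairs with $x_i=x_j$ drop out by \eqref{Wc}. By \eqref{We} and \eqref{wsum}, the remaining pairs contribute $O(\kappa^2R^d\ep^{-s}\omega(\ell))$. Integrating in time gives \eqref{ren}.
\end{proof}

\section{Gronwall argument}\label{sec:Gron}
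Write $f^t\coloneqq\mu_N^t-\mu^t$. The Gronwall argument is discrete: we bound from below the time needed to lose one scale.

\begin{proposition}\label{prop:step}
There is $c>0$ with the following property. If $\ell\ge N^{-1/d}$ is dyadic and $D_\ell(f^{t_0})\le\frac12$, then $D_\ell(f^t)\le1$ for all $t\in[t_0,T]$ such that $t-t_0\le c/(1+\omega(\ell))$.
\end{proposition}

\begin{proof}
The test functions in \eqref{defD} are uniformly bounded and Lipschitz, so $t\mapsto D_\ell(f^t)$ is continuous. It is thus enough to assume that $D_\ell(f^t)\le1$ on $[t_0,t_1]$, with $t_1-t_0\le c/(1+\omega(\ell))$, and to prove that $D_\ell(f^{t_1})\le\frac34$.

Fix $R\in[\ell,1]$, $a\in\R^d$ and $\phi\in\B(0,R)$. The field $v^t=\K*\mu^t$ is continuous in time and Lipschitz in space. Let $\zeta$ solve $\dot\zeta^t=v^t(\zeta^t)$ with $\zeta^{t_1}=a$. By \eqref{mass} and \eqref{vel3}, case (i) of Proposition \ref{prop:ren} applies with $\Lambda\lesssim1$. We subtract from \eqref{ren} the weak formulation of \eqref{limeq}. With $\Phi\coloneqq\nabla\phi(\cdot-\zeta^t)$, this gives
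\begin{equation}\label{evol}
\bigg|\Big[\int\phi(x-\zeta^t)\,df^t\Big]_{t_0}^{t_1}\bigg|\le\int_{t_0}^{t_1}|I|\,dt+C\ell^2R^{d-2}\Big(\ep+(t_1-t_0)\big(1+\ep^{-s}\omega(\ell)\big)\Big),
\end{equation}
where
\[
I\coloneqq\int\Phi\cdot(v-v(\zeta))\,df+\int\Phi\cdot(V-v)\,d\mu_N .
\]
Using \eqref{Vv}, we split $I=\Te_1+\dots+\Te_4$, with
\begin{align*}
\Te_1&\coloneqq\int\Phi\cdot(v-v(\zeta))\,df,\\
\Te_2&\coloneqq\int\Phi\cdot\Big(-\K_{\le\ell}*\mu+\K_{>1}*f+\sum_{R<r\le1}\K_r*f\Big)d\mu_N,\\
\Te_3&\coloneqq\sum_{\ell<r\le R}\int\Phi\cdot(\K_r*f)\,d\mu,\\
\Te_4&\coloneqq\sum_{\ell<r\le R}\int\Phi\cdot(\K_r*f)\,df .
\end{align*}
We show that each term is $O(\ell^\gamma R^{d-\gamma})$.

\medskip\noindent{\bf Estimate for $\Te_1$.}
The integrand is supported in $B(\zeta,R)$, where $|v-v(\zeta)|\lesssim R$. By \eqref{vel1}, its $\|\cdot\|_{(R)}$ norm is $O(1)$. We conclude with \eqref{testloc}.

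\medskip\noindent{\bf Estimate for $\Te_2$.}
By \eqref{vel1}, \eqref{vel2} and the condition $\gamma>1$, the field in parentheses is $O(\ell^\gamma R^{1-\gamma})$. By \eqref{mass}, $\int|\Phi|\,d\mu_N\lesssim R^{d-1}$.

\medskip\noindent{\bf Estimate for $\Te_3$.}
Since $\K_r$ is odd, the summand equals $-\int\K_r*(\mu\Phi)\,df$. We have $[\mu\Phi]_\theta\lesssim R^{-1-\theta}$, so \eqref{Krh} gives $\|\K_r*(\mu\Phi)\|_{(r)}\lesssim(r/R)^{1+\theta}$. This function is supported in $B(\zeta,3R)$. By \eqref{testloc} and the condition $\gamma<1+\theta$,
\[
|\Te_3|\lesssim R^d\sum_{\ell<r\le R}(r/R)^{1+\theta}(\ell/r)^\gamma\lesssim R^d(\ell/R)^\gamma .
\]

\medskip\noindent{\bf Estimate for $\Te_4$.}
The summand equals $\frac12\iint\mathsf k_r(x,y)\,df(x)\,df(y)$, where
\begin{equation}\label{kr}
\mathsf k_r(x,y)\coloneqq(\Phi(x)-\Phi(y))\cdot\K_r(x-y).
\end{equation}
For fixed $y$, the function $\mathsf k_r(\cdot,y)$ is supported in $B(y,2r)$ and satisfies $\|\mathsf k_r(\cdot,y)\|_{(r)}\lesssim R^{-2}r^{2-d}$. It vanishes unless $y\in B(\zeta,3R)$. We use \eqref{testloc} in $x$ and \eqref{mass} in $y$. Since $\gamma<2$,
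\[
|\Te_4|\lesssim R^d\sum_{\ell<r\le R}(r/R)^2(\ell/r)^\gamma\lesssim R^d(\ell/R)^\gamma .
\]

\medskip\noindent{\bf Conclusion.}
We insert these bounds into \eqref{evol}, note that $\ell^2R^{d-2}\le\ell^\gamma R^{d-\gamma}$, and take the supremum over $R,a,\phi$. This yields
\[
D_\ell(f^{t_1})\le\frac12+C\ep+C(t_1-t_0)\big(1+\ep^{-s}\omega(\ell)\big),
\]
with $C$ independent of $\ep$. We fix $\ep\le\ep_0$ with $C\ep\le\frac18$, and then choose $c$ so that the last term is at most $\frac18$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\ell_1$ be the power of $2$ in $[2\ell_0,4\ell_0)$, and set
\[
\ell_k\coloneqq2^{k-1}\ell_1,\qquad t_k\coloneqq\sum_{j=1}^k\frac c{1+\omega(\ell_j)} .
\]
By \eqref{mono}, a bound $D_{\ell_{k-1}}\le1$ implies $D_{\ell_k}\le\frac12$. Proposition \ref{prop:step} and induction show that $D_{\ell_k}(f^t)\le1$ for $0\le t\le\min\{t_k,T\}$, provided that $\ell_k\le1$. It remains to find $k$ with $t_k\ge T$.

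Suppose first that $(d,s)\ne(3,1)$, and take $k=\lceil2T/c\rceil$. Then $\ell_k\le C\ell_0$. Also $\omega(\ell_j)\le1$ for $j\le k$. This is automatic when $s<1$. When $1\le s<d-2$, it follows from $\omega(\ell_j)\lesssim\omega(\ell_0)$ and the hypothesis on $\omega(\ell_0)$, if the constant in the theorem is large enough. Hence $t_k\ge T$.

If $(d,s)=(3,1)$, let $a=\log(2N\ell_0^3)\ge\log2$. Then $1+\omega(\ell_j)\lesssim a+j$, and so
\[
t_k\ge c'\log\frac{a+k+1}{a+1}
\]
for some $c'>0$. Thus $t_k\ge T$ for some $k\lesssim a$, and then $\ell_k\le\ell_0e^{Ca}$.

In both cases $\ell_k$ is at most the number $\ell$ in \eqref{ellT}. The first bound in \eqref{concl} follows from \eqref{mono}, and the second from \eqref{testglob} with $r=1$.
\end{proof}

\section{Independent initial data}\label{sec:iid}

\subsection{The initial discrepancy}
Let $\ell_*\coloneqq(N^{-1}\log N)^{1/d}$ and $\gamma'\coloneqq\min\{\gamma,d/2\}$.

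\begin{lemma}\label{lem:iid}
Let $x_1^0,\dots,x_N^0$ be independent with law $\mu^0$. For large $N$, with probability at least $1-N^{-2}$, we have $D_{\ell_0}(f^0)\le1$ with $\ell_0=C\ell_*^{\gamma'/\gamma}$.
\end{lemma}

\begin{proof}
Let $\psi(x)=\prod_{k=1}^d(1-|x^k|)_+$. For dyadic $r\ge\ell_*$ and $a\in r\mathbb Z^d$, let $\psi_{r,a}=\psi((\cdot-a)/r)$. Only $O(N)$ of these functions meet the support of $\mu^0$. Each is bounded by $1$ and has variance $O(r^d)$ under $\mu^0$, and $Nr^d\ge\log N$. By Bernstein's inequality and a union bound, with probability at least $1-N^{-2}$ they all satisfy
\[
\Big|\int\psi_{r,a}\,df^0\Big|\lesssim\Big(\frac{r^d\log N}N\Big)^{1/2}=r^d(\ell_*/r)^{d/2}\le r^d(\ell_*/r)^{\gamma'} .
\]
Since $\sum_a\psi_{r,a}=1$, this also shows that a ball of radius $R\ge\ell_*$ has $|f^0|$-measure $O(R^d)$.

Let $2\ell_*\le R\le1$ and $\phi\in\B(a_0,R)$. The multilinear interpolant $I_r\phi=\sum_a\phi(a)\psi_{r,a}$ satisfies $\|\phi-I_r\phi\|_{L^\infty}\lesssim(r/R)^2$. The interpolation spaces are nested. Hence, for $2r\le R$, the difference $I_r\phi-I_{2r}\phi$ is a combination of $O((R/r)^d)$ functions $\psi_{r,a}$ with coefficients $O((r/R)^2)$. The same is true of $I_r\phi$ when $R/2<r\le R$. Telescoping down to the smallest dyadic $r\ge\ell_*$, we find
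\[
\Big|\int\phi\,df^0\Big|\lesssim R^d\sum_{\ell_*\le r\le R}(r/R)^2(\ell_*/r)^{\gamma'}+R^d(\ell_*/R)^2\lesssim R^d(\ell_*/R)^{\gamma'}\le\ell_*^{\gamma'}R^{d-\gamma}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iid}]
If $d=2$, then $s=0$, and Lemma \ref{lem:iid} gives $\ell_0^\gamma\lesssim(N^{-1}\log N)^{1/2}$. If $d\ge3$, we may replace $\gamma$ by $\gamma'>1$, which does not change \eqref{rate}. The lemma then gives $N\ell_0^d\lesssim\log N$, and in particular $\omega(\ell_0)\to0$ when $s<d-2$. In all cases, Theorem \ref{thm:main} applies with $\ell\le\ell_0(\log N)^C$.
\end{proof}

\subsection{Fluctuations}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
Constants may now depend on higher derivatives of $\mu$. The field $v$ has bounded derivatives of all orders. Summing \eqref{Krh} as in Lemma \ref{lem:vel} shows that $\phi\mapsto\K*(\mu^\tau\nabla\phi)$ is bounded on $C^{k,\theta}$ for each $k\ge1$. Picard iteration along the flow of $v$ therefore gives a unique solution $\phi^\tau$ in these spaces, and it is bounded together with all its derivatives in $(\tau,x)$.

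Take $\theta=\frac34$ and $\gamma=\frac32$. By Lemma \ref{lem:iid} and Theorem \ref{thm:main}, with probability at least $1-N^{-2}$ we have $D_\ell(f^\tau)\le1$ on $[0,T]$, for a dyadic $\ell$ between $N^{-1/3}$ and $N^{-1/3}(\log N)^C$. For a time-independent function $\phi$, define
\[
\mathcal R^\tau(\phi)\coloneqq\int\phi\,d(f^\tau-f^0)-\int_0^\tau\!\!\int\mathcal L^\sigma\phi\,df^\sigma\,d\sigma .
\]
We claim that
\begin{equation}\label{Rbound}
|\mathcal R^\tau(\phi)|\lesssim\ell^2(\log N)\|\phi\|_{C^3}\qquad\forall\tau\in[0,T].
\end{equation}

Let $\|\phi\|_{C^3}\le1$. We apply Proposition \ref{prop:ren}(ii) with $\ep=\ep_0$, noting that $\omega(\ell)\lesssim\log N$. Up to an error $O(\ell^2\log N)$, the quantity $\mathcal R^\tau(\phi)$ is then the time integral of
\begin{multline*}
\int\nabla\phi\cdot V\,d\mu_N-\int\nabla\phi\cdot v\,d\mu-\int\mathcal L\phi\,df\\
=-\int\nabla\phi\cdot(\K_{\le\ell}*\mu)\,d\mu_N+\int\K_{\le\ell}*(\mu\nabla\phi)\,df+\int\nabla\phi\cdot(\K_{>\ell}*f)\,df .
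\end{multline*}
The first two terms on the right are $O(\ell^2)$, by \eqref{Krh} with $\alpha=1$. In the third, the part $\K_{>1}$ contributes $O(\ell^{2\gamma})$, by \eqref{vel2} and \eqref{testglob}. The part $\K_r$ contributes $\frac12\int g_r\,df$, where $g_r(y)=\int\mathsf k_r(x,y)\,df(x)$ and $\mathsf k_r$ is given by \eqref{kr} with $\Phi=\nabla\phi$. For $j,k\le2$, we have $|\nabla_x^{\otimes j}\nabla_y^{\otimes k}\mathsf k_r|\lesssim r^{-1-j-k}$. So \eqref{testloc} gives $\|g_r\|_{(r)}\lesssim r^2(\ell/r)^\gamma$, and \eqref{testglob} gives
\[
\sum_{\ell<r\le1}\Big|\int g_r\,df\Big|\lesssim\sum_{\ell<r\le1}r^2(\ell/r)^3\lesssim\ell^2 .
\]
This proves \eqref{Rbound}.

Fubini's theorem and the equation for $\phi^\tau$ yield the identity
\[
\int\varphi\,df^t-\int\phi^0\,df^0=\mathcal R^t(\varphi)-\int_0^t\mathcal R^\tau(\partial_\tau\phi^\tau)\,d\tau .
\]
With \eqref{Rbound}, this gives \eqref{clt}. The last assertion follows from the central limit theorem for the independent variables $\phi^0(x_i^0)$.
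\end{proof}

\section{Dimensions four and higher}\label{sec:fail}
The bound \eqref{We} reflects the force carried by a chain of equally spaced particles. When $s=d-2\ge2$, such chains are strong enough to gather a macroscopic mass in vanishing time.

\begin{proof}[Proof of Proposition \ref{prop:fail}]
Let $h=N^{-1/d}$ with $N$ large. Constants may depend on $\mu^0$ and $A$.

Suppose that $m$ particles move with speeds at most $U$ and a fixed barycenter, while all the others are at rest. Suppose also that they are joined by a tree whose edges have length at most $r\le h$. For each edge $\{i,j\}$, let $F_{ij}$ be $N$ times the sum of the velocities on the side of the edge containing $i$. Let all other forces vanish. Then \eqref{adm1} holds, and \eqref{adm2} holds provided that
\begin{equation}\label{speed}
NmU\le Ar^{1-d}.
\end{equation}

Choose a configuration satisfying the conclusion of Lemma \ref{lem:iid}; here $\gamma'=\gamma$. Let $n_0=\lceil\log N\rceil$. Since $\mu^0(0)>0$, the discrepancy bound gives constants $M,c>0$ such that, for $n_0\le n\le cN$, the ball $B_n\coloneqq B(0,Mhn^{1/d})$ contains at least $2n$ of its points. We obtain the initial datum by placing $n_0$ of the particles at the origin. This changes the integrals in \eqref{defD} by $O(\ell_*^d)$, so the required bound on $D_{\ell_0}$ holds with a larger $C$.

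We now enlarge this aggregate step by step. Suppose that it has $n\le cN$ particles, located at a point $a\in B_n$, and that no other particle has moved. At least $n$ other particles lie in $B_n$. Let $k=\lceil n^{1/(d+1)}\rceil$. We can cover $B_n$ by at most $n/k$ cubes of side $O(hk^{1/d})$, and one of them contains $k$ of these particles. Hence there is a polygonal path that starts at $a$, visits these $k$ particles, and has length
\[
O(hn^{1/d}+hk^{1+1/d})=O(hn^{1/d}).
\]
Mark $\lfloor n/2\rfloor$ equally spaced points along the path, including its ends. Mark also their reflections through $a$, and one more point at $a$ if $n$ is odd. These $n$ points have barycenter $a$. With or without the $k$ visited particles, they are joined by a tree with edges of length at most $r=Chn^{1/d-1}\le h$.

We move the particles of the aggregate to the marked points by a homothety centered at $a$. We then contract them, together with the $k$ visited particles, to their common barycenter by a second homothety. This barycenter lies in $B_n\subset B_{n+k}$. The edges have length at most $r$ throughout, and each particle travels a distance $O(hn^{1/d})$. By \eqref{speed}, the step can be performed admissibly in a time
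\[
O\big(hn^{1/d}\cdot Nnr^{d-1}\big)=O(n^{3-d}).
\]

Doubling $n$ takes $O(n/k)$ steps, hence a time $O(n^{4-d-\frac1{d+1}})=O(n^{-\frac1{d+1}})$. Summing over the doublings, the aggregate contains more than $cN$ particles at a time $t_N\lesssim(\log N)^{-1/(d+1)}$. After that we keep all the particles at rest.
\end{proof}

\end{document}
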